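\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}^1}
\DeclareMathOperator{\lcm}{lcm}

\title{Ritt's second theorem for rational functions of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the irreducible components of fixed genus of the curves $f(X)=h(Y)$, for arbitrary complex rational functions $f$ and $h$, provided that both projections of the component have large degree. Apart from one explicit family, they all come from equivariant maps between curves of genus at most $1$. We deduce the analogue for rational functions of Ritt's second theorem, with finitely many pairs of degrees left over. We also show that in large genus some curves over $\overline{\mathbb{Q}}$ are not birational to any such component. The proof rests on an isoperimetric inequality and does not use the classification of finite simple groups.
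\end{abstract}

\tableofcontents

\section{Introduction}

Two rational functions $f$ and $h$ define a curve $f(X)=h(Y)$. Its rational components are the solutions of the functional equation $f\circ P=h\circ Q$, and its components of genus at most $1$ govern its points over number fields. In 1922, Ritt \cite{Ritt} solved the functional equation in indecomposable polynomials. For rational functions the problem has remained open; see \cite{Fried22,Pak22} for recent accounts. A basic obstacle is that the curve may be reducible, in which case the ramification of $f$ and $h$ determines only the sum of the Euler characteristics of the components. This paper treats the components one at a time, with no hypothesis on $f$ and $h$.

A \emph{relation} is a triple $(C,x,y)$, where $C$ is a smooth projective curve and $x,y$ are nonconstant functions with $\C(x,y)=\C(C)$ and $\C(x)\cap\C(y)\neq\C$. Equivalently, $C$ is the normalization of a component of a curve with separated variables. By L\"uroth's theorem,
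\[
\C(x)\cap\C(y)=\C(t),\qquad t=f(x)=h(y).
\]
We call $(f,h)$ the \emph{minimal pair}. Every other pair giving the same component is $(\psi\circ f,\psi\circ h)$ for some $\psi$. Relations are considered up to \emph{equivalence}, meaning M\"obius changes of $x$, $y$ and $t$, and the exchange of $x$ with $y$. A finite map to $\PP$ is \emph{special} if its Galois closure has genus at most $1$.

\begin{mainthm}\label{A}
For every $g$ there is $N(g)$ with the following property. Let $(C,x,y)$ be a relation of genus $g$ with $\deg x,\deg y\geq N(g)$. Then, up to equivalence, either
\begin{enumerate}
\item[(I)] $f$ and $y$ are special; or
\item[(II)] $f=X^p(1-X)^q$ and $h=\lambda f$, with $p,q$ coprime positive integers and $\lambda\in\C^*$.
\end{enumerate}
In both cases $g\leq1$.
\end{mainthm}

\begin{table}[h]
\centering
\begin{tabular}{@{}lll@{}}
\toprule
\textbf{Reference} & \textbf{Functions} & \textbf{Components}\\
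\midrule
Ritt \cite{Ritt}, Bilu--Tichy \cite{BT} & Polynomials & Rational, at most two points at infinity\\
Avanzi--Zannier \cite{AZ} & Polynomials, $h=\lambda f$ & Rational\\
Pakovich \cite{Pak18} & Rational, $\deg h\gg\deg f$ & The whole curve, assumed irreducible\\
\midrule
Theorem \ref{A} & Arbitrary rational & Any, with large bidegree\\
\bottomrule
\end{tabular}
\caption{Results on components of small genus.}
\end{table}

\subsection{The two families}\label{families}

Both cases are explicit. Suppose that $f$ is special, and write it as $W/A_1\to W/A$, where $W$ is its Galois closure. Let $Z$ be a normalized component of the pullback of $W$ by $h$, with stabilizer $B\leq A$. Then $Z\to W$ is $B$-equivariant. For a suitable choice of $Z$ we have $C=Z/(B\cap A_1)$, and $x$, $y$ are the induced maps to $W/A_1$ and $Z/B$. In case (I), both $W$ and $Z$ have genus at most $1$. Conversely, any such equivariant map with $W/A_1$ and $Z/B$ rational gives a solution of $f(x)=h(y)$. Ritt's identities for powers and Chebyshev polynomials arise in this way.

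For (II), put $F=X^p(1-X)^q$ and $\mu=p+q$, and choose $c$ with $c^q=\lambda$. The functions
\begin{equation}\label{param}
x=\frac{1-cz^p}{1-cz^{\mu}},\qquad y=z^qx
\end{equation}
satisfy $1-x=cz^p(1-y)$. Hence they generate $\C(z)$ and $F(x)=\lambda F(y)$. Their degree is $\mu$ if $\lambda\neq1$ and $\mu-1$ if $\lambda=1$. So \eqref{param} parametrizes the whole curve in the first case, and the complement of the diagonal in the second. We call these relations \emph{exceptional}. They appear in \cite{AZ}.

\subsection{Specialization to indecomposable functions}

Ritt's theorem concerns indecomposable functions. In that setting only one of the two degrees needs to be large.

\begin{mainthm}\label{B}
There is an absolute constant $N$ with the following property. Let $P,Q\in\C(z)$ be indecomposable, with $\C(P)\neq\C(Q)$ and $\deg P\geq\max(N,\deg Q)$. Suppose that $f\circ P=h\circ Q$, where $(f,h)$ is the minimal pair. Then, up to M\"obius transformations, one of the following holds:
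\begin{enumerate}
\item[(I)] $f$ or $h$ is special;
\item[(II)] $(P,Q)$ is the pair $(x,y)$ of \eqref{param};
\item[(III)] $P$ is the function $x$ of \eqref{param} with $\lambda=\pm1$, and $Q$ is the quotient by the involution of $\PP$ which exchanges $x$ and $y$.
\end{enumerate}
\end{mainthm}

\subsection{Curves without a separated model}

Let $\Sigma_g\subseteq M_g$ be the set of curves birational to a component of some curve $f(X)=h(Y)$. It contains the hyperelliptic locus, of dimension $2g-1$.

\begin{mainthm}\label{C}
The Zariski closure of $\Sigma_g$ has dimension $(2+o(1))g$ as $g\to\infty$. In particular, for every large $g$, some curve of genus $g$ over $\overline{\mathbb{Q}}$ is not birational to a component of any curve $f(X)=h(Y)$.
\end{mainthm}

As we recall it, the question whether every curve has an equation with separated variables was raised by Zieve on MathOverflow. Since $\deg f$ and $\deg h$ are unbounded, counting parameters cannot decide it over $\overline{\mathbb{Q}}$.

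\subsection{Comparison with earlier work}

The approach to Ritt's theorem through the genus of $f(X)=h(Y)$ is due to Fried \cite{Fried73}. Pakovich \cite{Pak09} and Zieve \cite{Zieve} extended the theorem to Laurent polynomials. For rational functions, Pakovich \cite{Pak18} proved that if the curve is irreducible and $f$ is fixed and not special, then the genus grows linearly with $\deg h$. Bounds for individual components are given in \cite{Pak22}, under hypotheses on the fiber powers of $f$; see also \cite{Fried22}. These results take effect when $\deg h$ is much larger than $\deg f$.

The closest work in method is that of Neftin and Zieve \cite{NZ}. Using the classification of finite simple groups, they determine the monodromy of indecomposable covers of large degree and bounded genus. Along the way they study $f(X)=f(Y)$ and irreducible fiber products of covers of equal degree. The principle that a fiber product of small genus has almost constant ramification in each fiber appears there, and we understand that Do and Zieve have also applied it to irreducible curves $f(X)=h(Y)$. We claim no novelty for that principle in the irreducible case. Our contribution is to prove it for an arbitrary component, whose bidegree may be far smaller than $\deg f$ and $\deg h$, and to carry out the classification in that generality.

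\subsection{Strategy and methods}

A general fiber of $t$ is the edge set of a connected bipartite graph, and monodromy acts transitively on the edges. An edge whose ends lie in local monodromy cycles of different lengths produces ramification of $x$ or $y$. By Riemann--Hurwitz there are few such edges. An isoperimetric inequality (\S\ref{graph}) then shows that $f$ ramifies like a covering of a Euclidean orbifold, outside boundedly many points (\S\ref{partI}). In \S\ref{partII} we compute the cost of those points and prove Theorem \ref{A}. Theorems \ref{B} and \ref{C} follow in \S\ref{ritt} and \S\ref{moduli}.

\subsection{Applications and remaining cases}

\begin{itemize}
\item Suppose that $f(X)=h(Y)$ has infinitely many points over a number field. By Faltings' theorem and Theorem \ref{A}, some component is of type (I) or (II), or has a projection of degree below an absolute constant.
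\item We have not computed the constants. Theorem \ref{B} leaves finitely many pairs $(\deg P,\deg Q)$ unclassified. Relations with a decomposable projection and a projection of small degree are not classified here either.
\end{itemize}

\subsection{Conventions}

We work over $\C$. For a relation we write $a=\deg x$, $b=\deg y$ and $m=\deg f$. The total ramification of $x$ and of $y$ is
\[
R_x=2g-2+2a,\qquad R_y=2g-2+2b.
\]
The \emph{index} of a point is its ramification index. The \emph{total index} of a set of points is the sum of their indices.

\section{The graph of a relation}\label{graph}

\subsection{Monodromy}

Fix a general value $t_0$. Let $\Gamma$ be the bipartite graph with vertex sets $U=f^{-1}(t_0)$ and $V=h^{-1}(t_0)$, and with one edge $(x(\pi),y(\pi))$ for each $\pi\in C$ over $t_0$. It has no multiple edges, since $x,y$ generate $\C(C)$. Vertices of $U$ have valence $a$, and vertices of $V$ have valence $b$.

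The monodromy group of $t\colon C\to\PP$ acts on $\Gamma$, transitively on edges. The set of components of $\Gamma$ is an equivariant quotient of both $U$ and $V$. It therefore corresponds to a field between $\C(t)$ and $\C(x)\cap\C(y)$, so $\Gamma$ is connected. Let $n$ be the number of vertices of $U$ within distance $2$ of a given vertex of $U$. Then $b\leq n\leq m$.

For $c\in\PP$, let $\sigma_c$ be the local monodromy, and let $\ell_c(w)$ be the length of its cycle through a vertex $w$. Cycles in $U$, in $V$ and on edges correspond to points over $c$ of the three curves. Suppose that $\pi\in C$ lies over points of index $e$ for $f$ and $e'$ for $h$, and put $L=\lcm(e,e')$. Then $\pi$ corresponds to $L$ edges, and has index $L/e$ for $x$ and $L/e'$ for $y$. Each of these edges thus contributes
\begin{equation}\label{edge}
\frac1e-\frac1L\quad\text{to }R_x,\qquad\qquad \frac1{e'}-\frac1L\quad\text{to }R_y.
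\end{equation}

\begin{lemma}\label{common}
Suppose that $f$ and $h$ have at most $M$ points over $c$, and that $x$ and $y$ have index at most $M$ at all points of $C$ over $c$. Then the indices of $f$ and $h$ over $c$ have a common divisor $d$ with $m/d=O_M(1)$.
\end{lemma}

\begin{proof}
The graph $\Gamma/\langle\sigma_c\rangle$ is connected and has at most $2M$ vertices. The indices of adjacent vertices have ratio $(L/e')/(L/e)$, a quotient of integers at most $M$. So the vector of all indices is proportional to a bounded integer vector. Take $d$ to be their greatest common divisor.
\end{proof}

\subsection{An isoperimetric inequality}

For a set $S$ of vertices, let $\partial S$ be the number of edges with exactly one end in $S$. The averaging argument below is that of Babai--Szegedy \cite{BS} and Coulhon--Saloff-Coste \cite{CS}.

\begin{lemma}\label{iso}
If $|S\cap U|\leq m/2$, then $\partial S\geq\frac{a}{36}\min(|S\cap U|,n)$.
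\end{lemma}

\begin{proof}
Let $T$ be the set of edges whose end in $U$ lies in $S$. It has $a|S\cap U|$ elements, at most half of all edges, and we may assume it is nonempty. Measure distances between edges in the line graph. By transitivity, the size $v_r$ of a ball of radius $r$ does not depend on its center. Let $r$ be minimal with $v_r\geq2|T|$.

For each ordered pair of edges at distance at most $r$, divide a unit mass equally among the shortest chains joining them. A chain has at most $r+1$ edges. By transitivity, the chains through any one edge have total mass at most $(r+1)v_r$. At least $|T|v_r/2$ of the pairs begin in $T$ and end outside $T$, and every chain joining such a pair contains an edge counted by $\partial S$. Hence
\[
\partial S\geq\frac{|T|}{2(r+1)}.
\]
A ball of radius $3$ contains at least $an$ edges. By minimality of $r$ there is a geodesic of length $r$. The balls of radius $3$ centered on it at positions $0,7,14,\ldots$, up to $r-4$, are disjoint and lie in a ball of radius $r-1$. So $(r-3)an/7\leq v_{r-1}<2|T|$. This gives
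\[
\partial S\geq\frac{|T|}{8+28|T|/(an)}\geq\frac{\min(|T|,an)}{36}.\qedhere
\]
\end{proof}

\section{Special maps and signatures}

\subsection{Special maps}

\begin{lemma}\label{twelve}
Let $f$ be a special rational function of degree greater than $60$. Let $c\in\PP$, and let $o$ be the least common multiple of the indices over $c$. The points over $c$ of index less than $o$ have total index at most $12$.
\end{lemma}

\begin{proof}
Write $f\colon W/A_1\to W/A$, with $W$ the Galois closure. If $W$ is rational, then $A$ is cyclic or dihedral. As $A_1$ contains no nontrivial normal subgroup of $A$, it is trivial or generated by a reflection. An inertia group containing a reflection has order $2$, and a reflection fixes at most two points of $A/A_1$.

If $W$ has genus $1$, then $o\leq6$. The points in question have index at most $3$. They are branch points of $W\to W/A_1$, so there are at most four.
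\end{proof}

\begin{lemma}\label{special}
Suppose that $f$ is special and $b>60$. Then $y$ has at most $2R_y/(b-12)$ branch points. If $b>84g+936$, then $y$ is special.
\end{lemma}

\begin{proof}
The map $y$ is a component of the pullback of $f$ by $h$. Its local monodromies are thus conjugates of powers of the $\sigma_c|_U$, restricted to a set of $b$ points. Let $o_i$ be the orders of these powers. By Lemma \ref{twelve},
\[
2g-2+2b=R_y\geq(b-12)\sum_i(1-1/o_i).
\]
This gives the first claim. If the sum exceeds $2$, it is at least $2+\frac1{42}$, and then $b\leq84g+936$. Otherwise the curve $Z$ of \S\ref{families}, whose inertia groups have orders $o_i$, has genus at most $1$.
\end{proof}

We record some facts about $F=X^p(1-X)^q$, with $\gcd(p,q)=1$ and $\mu=p+q$. It has ramification type $(p,q)$ over $0$, type $(\mu)$ over $\infty$, and one further critical point, which is simple, with value $w_0\in\C^*$. Its monodromy group contains a $\mu$-cycle and a transposition of two points at distance $p$ along that cycle, so it is $S_\mu$. In particular $F$ is indecomposable, and is not special for large $\mu$. The function $x$ of \eqref{param} is branched over each simple root of $F-\lambda w_0$, so it has at least $\mu-2$ branch points. The same bound holds for $y$.

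\subsection{Signatures and defects}

\begin{definition}
A signature is a function $\nu\colon\PP\to\{1,2,3,4,6,\infty\}$ with $\sum_c(1-1/\nu(c))=2$. Its cusps are the points where $\nu=\infty$. A defect of $f$ is a point whose image $c$ is not a cusp and whose index differs from $\nu(c)$.
\end{definition}

The values other than $1$ of a signature are $(2,2,2,2)$, $(3,3,3)$, $(2,4,4)$, $(2,3,6)$, $(2,2,\infty)$ or $(\infty,\infty)$. Let $\delta$ be the total index of the defects of $f$, and let $k$ be the number of points of $f$ over cusps. Summing over the defects, with $e$ the index and $\nu$ the value at the image, put
\[
\alpha=\sum\frac{e-\gcd(e,\nu)}{\nu},\qquad \beta=\sum\frac{\nu-\gcd(e,\nu)}{\nu}.
\]
Define $\delta',k',\alpha',\beta'$ in the same way for $h$. Riemann--Hurwitz for $f$ says that $\sum(e/\nu-1)=-2$, summed over all points. Therefore
\begin{equation}\label{GB}
\beta+k=\alpha+2,\qquad\beta'+k'=\alpha'+2.
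\end{equation}
If $\alpha=0$, then every index away from the cusps divides $\nu$, so $f$ is special. Otherwise $\alpha\geq1/6$.

\begin{lemma}\label{cost}
Let $R_x^\infty$ and $R_y^\infty$ be the parts of $R_x$ and $R_y$ lying over cusps. Up to errors of absolute value at most $2\delta\delta'$,
\[
R_y=a\alpha+b\beta'+R_y^\infty,\qquad R_x=b\alpha'+a\beta+R_x^\infty.
\]
\end{lemma}

\begin{proof}
Apply \eqref{edge} over each $c$ that is not a cusp. An edge with no end in a defect contributes nothing. A defect of $f$ of index $e$ meets $ea$ edges. Each contributes $(e-\gcd(e,\nu))/(e\nu)$ to $R_y$, if its other end is not in a defect. A defect of $h$ of index $e'$ meets $e'b$ edges. Under the same proviso, each contributes $(\nu-\gcd(e',\nu))/(e'\nu)$. In total at most $\delta\delta'$ edges have both ends in defects, and each causes an error at most $2$. The second formula is symmetric.
\end{proof}

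\section{Proof of the classification, Part I}\label{partI}

In this section we produce a signature with few defects.

\begin{proposition}\label{uniform}
Let $K\geq2$. Consider a relation with $a\geq b$ and $R_x\leq Ka$. If $n$ is large in terms of $K$, there is a signature for which $\delta=O_K(1)$ and $\delta'=O_K(a/b)$.
\end{proposition}

\begin{proof}
Put $\varphi_c=1/\ell_c$, and let $D_c$ be the sum of $|\varphi_c(u)-\varphi_c(v)|$ over all edges $(u,v)$. By \eqref{edge},
\begin{equation}\label{budget}
\sum_cD_c\leq R_x+R_y\leq2Ka.
\end{equation}
Let $1/\nu_0(c)$ be a value of $\varphi_c$ which is a median on $U$. For $s\in(0,1)$, put $S_s=\{\varphi_c>s\}$ if $s\geq1/\nu_0(c)$, and $S_s=\{\varphi_c\leq s\}$ otherwise. Each $S_s$ contains at most half of $U$. Since $n\leq m$, Lemma \ref{iso} gives
\[
\sum_{u\in U}\Big|\varphi_c(u)-\frac1{\nu_0(c)}\Big|=\int_0^1|S_s\cap U|\,ds\leq\frac mn\cdot\frac{36}a\int_0^1\partial S_s\,ds=\frac{36m}{an}D_c.
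\]
Riemann--Hurwitz for $f$ reads $\sum_c\sum_{u\in U}(1-\varphi_c(u))=2m-2$. Hence
\[
\Big|\sum_c\Big(1-\frac1{\nu_0(c)}\Big)-2\Big|\leq\frac{72K+2}{n}<\frac1{42}
\]
for large $n$. The values of $\nu_0$ other than $1$ are therefore $(2,2,2,2)$, $(3,3,3)$, $(2,4,4)$, $(2,3,6)$, $(2,2,r)$ or $(r,r')$, with $r,r'>42$. Replacing $r$ and $r'$ by $\infty$ gives a signature $\nu$.

Suppose that $c$ is not a cusp. Let $S$ be either $\{\ell_c<\nu(c)\}$ or $\{\ell_c>\nu(c)\}$. It contains at most half of $U$. Since $\nu(c)\leq6$, the function $\varphi_c$ changes by at least $1/42$ along any edge leaving $S$. Thus $\partial S\leq42D_c\leq84Ka$. For large $n$ the minimum in Lemma \ref{iso} cannot be $n$, so $|S\cap U|=O(D_c/a)$. Moreover
\[
b|S\cap V|\leq a|S\cap U|+\partial S=O(D_c).
\]
Sum over $c$ and both choices of $S$, and apply \eqref{budget}.
\end{proof}

\begin{corollary}\label{bounded}
Suppose that $a\geq b$, that $R_y\leq Kb$ with $K\geq2$, and that $f$ is not special. If $b$ is large in terms of $K$, then $a=O_K(b)$, and there is a signature for which $\delta,\delta',k,k'$ are $O_K(1)$.
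\end{corollary}

\begin{proof}
We have $R_x\leq Ka$ and $n\geq b$, so Proposition \ref{uniform} applies. By Lemma \ref{cost}, $a/6\leq Kb+O_K(a/b)$. Hence $a=O_K(b)$ and $\delta'=O_K(1)$. Equation \eqref{GB} bounds $k$ and $k'$.
\end{proof}

\section{Proof of the classification, Part II}\label{partII}

In this section, implied constants depend only on $g$ and on the integer $k_0$ below. The degrees of $x$ and $y$ are taken large in terms of these constants. We often use that if $e$ is large and $e-\gcd(e,e')=O(1)$, then $e$ divides $e'$.

\subsection{Functions with few zeros and poles}

\begin{proposition}\label{mult}
Fix $g$ and $k_0$. Let $(C,x,y)$ be a relation of genus $g$ with $\deg x$ and $\deg y$ large. Suppose that $f_1(x)=h_1(y)$, where each of $f_1$ and $h_1$ has between $3$ and $k_0$ distinct zeros and poles in total. Then each has exactly three, and the relation is exceptional.
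\end{proposition}

\begin{proof}
Write $f_1=\psi\circ f$ and $h_1=\psi\circ h$. Any three fibers of $f$ contain at least $m+2>k_0$ points. So $\psi$ has one zero and one pole, which we place at $0$ and $\infty$. We may thus assume $(f_1,h_1)=(f,h)$.

Use the signature with cusps $0$ and $\infty$. Then $\beta=\beta'=0$, $\alpha=k-2$ and $\alpha'=k'-2$. Also $\delta\leq2\alpha$ and $\delta'\leq2\alpha'$. Lemma \ref{cost} gives
\begin{equation}\label{two}
(k-2)a+R_y^\infty=2b+O(1),\qquad(k'-2)b+R_x^\infty=2a+O(1).
\end{equation}

\medskip\noindent\textbf{(Step 1.)} \emph{We may assume that $k=3$ and $a\geq b-O(1)$.}

Order $x,y$ so that $a\geq b$. Then $k\leq4$. If $k=4$, then $a=b+O(1)$ and $k'\leq4$. If moreover $k'=3$, exchange $x$ and $y$.

Suppose that $k=k'=4$. Then $R_x^\infty$ and $R_y^\infty$ are bounded. Lemma \ref{common} gives common divisors $d_0$ and $d_\infty$ of the indices over $0$ and $\infty$. Both divide $m$ with bounded quotient, so $d=\gcd(d_0,d_\infty)>1$. Then $t$ is a $d$-th power in both $\C(x)$ and $\C(y)$. Two $d$-th roots of $t$ differ by a constant factor, so they lie in $\C(x)\cap\C(y)=\C(t)$. This is impossible.

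\medskip
After changing the coordinates $x$ and $t$, we have
\[
t=w^d,\qquad w=F(x)=x^p(1-x)^q,\qquad p\leq q,\quad\gcd(p,q)=1,
\]
for some $d\geq1$. Let $C'$ be the curve with function field $\C(y,w)$. If $h$ were an $r$-th power for a prime $r\mid d$, then $w^{d/r}$ would lie in $\C(x)\cap\C(y)$. So $C'$ is a cyclic cover of degree $d$ of the $y$-line, and $C\to C'$ has degree $j=b/d\leq\mu$. The ramification of $w\colon C'\to\PP$ over $w_0$ is that of $h$ over $w_0^d$, so it is bounded.

\medskip\noindent\textbf{(Step 2.)} \emph{If $j<\mu$, the relation is exceptional with $\lambda=1$.}

The curve $C$ is a component of the fiber product of $F$ and $w\colon C'\to\PP$. Each point in a general fiber of $w$ therefore determines a $j$-element subset of the fiber of $F$. Since $F$ has monodromy $S_\mu$, every subset occurs the same number $r$ of times, and $a=r\binom{\mu-1}{j-1}$.

The monodromy at $w_0$ is a transposition on the fiber of $F$. So it moves at least $2r\binom{\mu-2}{j-1}$ points in the fiber of $w$, and this number must be bounded. As $a$ is large, it follows that $\mu$ is large, $j=\mu-1$ and $r=O(1)$. Taking complements of subsets gives a function $x'$ of degree $r$ on $C'$ with $F(x')=w$.

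The map $C\to C'$ is the pullback by $x'$ of the second projection of
\[
\frac{F(X)-F(X')}{X-X'}=0.
\]
This projection is simply branched over the $\mu-2$ simple roots of $F-w_0$. It also has a point of index $q$ over $0$ and a point of index $p$ over $1$. The function $x'$ has bounded degree and bounded ramification. Hence $C\to C'$ has total ramification at least $r\mu+q+p-O(1)$. By Riemann--Hurwitz this is at most $2\mu+O(1)$, so $r=1$.

Thus $w\colon C'\to\PP$ has exactly one branch point in $\C^*$. The deck group of $C'$ over the $y$-line multiplies $w$ by the $d$-th roots of unity, so $d=1$. Therefore $\C(y)=\C(x')$, as required.

\medskip\noindent\textbf{(Step 3.)} \emph{If $j=\mu$, then $d=1$ and $k'=3$.}

Now $C$ is the whole fiber product, and $w$ has degree $a$ on $C'$. Letting $e$ run over the orders of the poles and zeros of $w$ on $C'$, put
\[
J=\sum_{\text{poles}}\big(\mu-\gcd(\mu,e)\big)+\sum_{\text{zeros}}\big(p-\gcd(p,e)+q-\gcd(q,e)\big).
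\]
The total ramification of $C\to C'$ is $a+J+O(1)$. By Riemann--Hurwitz, $C'$ is rational, $\mu$ is large, and
\begin{equation}\label{J}
a+J=2\mu+O(1).
\end{equation}
If every pole had order divisible by $\mu$ and every zero had order divisible by $q$, then $\mu q$ would divide $a$, contradicting \eqref{J}. Hence $J\geq q/2\geq\mu/4$, and
\begin{equation}\label{seven}
a\leq\tfrac74\mu+O(1).
\end{equation}
Since $a\geq d\mu-O(1)$, we get $d=1$ and $w=h(y)$.

The numbers $\gcd(p,e)$ and $\gcd(q,e)$ are coprime divisors of $e$. Their sum is therefore at most $e+1$, and it is at most $e/2+2$ unless one of them equals $e$. In particular $J\geq k'\mu-2a-k'$. By \eqref{J}, $(k'-2)\mu\leq a+O(1)$, and \eqref{seven} gives $k'=3$.

\medskip\noindent\textbf{(Step 4.)} \emph{If $j=\mu$, the relation is exceptional.}

Suppose first that $h$ has one zero, of order $a$, and two poles, of orders $p'\leq q'$. Then \eqref{J} becomes
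\[
\big(p'-\gcd(\mu,p')\big)+\big(q'-\gcd(\mu,q')\big)+\big(p-\gcd(p,a)\big)+\big(q-\gcd(q,a)\big)=O(1).
\]
All four terms are nonnegative, so $q'\mid\mu$ and $q\mid a$. By \eqref{seven} we have $a/q\leq3$. Hence $\gcd(p,a)\leq3$ and $p=O(1)$, and \eqref{seven} now gives $a=q$. Since $q/2\leq q'<\mu$, we get $q'=\mu/2$. Then $p'=\mu/2-p$ is large, so it divides $\mu$. But it lies strictly between $\mu/3$ and $\mu/2$, a contradiction.

So $h$ has one pole, of order $a$, and two zeros, of orders $p'\leq q'$. Now \eqref{J} becomes
\[
\big(\mu-\gcd(\mu,a)\big)+\sum_{e=p',q'}\big(e-\gcd(p,e)-\gcd(q,e)\big)=O(1).
\]
Each term is at least $-1$. Hence $\mu\mid a$, so $a=\mu$ by \eqref{seven}, and $q'$ divides $p$ or $q$. As $p<\mu/2\leq q'$ and $q<2q'$, we conclude that $q'=q$ and $p'=p$. Thus $h=\lambda F$ after a change of the coordinate $y$.
\end{proof}

\subsection{Proof of Theorem \ref{A}}

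If $f$ or $h$ is special, Lemma \ref{special} gives (I). Assume that neither is special, and that $a\geq b$. Take the signature of Corollary \ref{bounded} with $K=3$. Then $\alpha,\alpha'>0$ and $a=O(b)$, and Lemma \ref{cost} gives
\begin{equation}\label{main}
a\alpha+b\beta'+R_y^\infty=2b+O(1),\qquad b\alpha'+a\beta+R_x^\infty=2a+O(1).
\end{equation}

\medskip\noindent\textbf{(Case 1.)} \emph{There are no cusps.} By \eqref{GB} we have $\beta'>2$, which contradicts \eqref{main}.

\medskip\noindent\textbf{(Case 2.)} \emph{There are two cusps.} Place them at $0$ and $\infty$. By \eqref{GB} we have $k,k'\geq3$, so Proposition \ref{mult} gives (II).

\medskip\noindent\textbf{(Case 3.)} \emph{There is one cusp.} Arrange that $\nu(\pm1)=2$ and $\nu(\infty)=\infty$. The numbers $\alpha,\alpha',\beta,\beta'$ are integers, and \eqref{main} gives $\beta,\beta'\leq1$. Define $s$ by $s+s^{-1}=2t$. The function $f^2-1$ has $2\beta$ zeros of odd order. So if $\beta=0$, then $s\in\C(x)$, and $s$ has $k=\alpha+2\geq3$ zeros and poles there. If $\beta=1$, then $\C(x,s)$ is a rational quadratic extension of $\C(x)$, in which $s$ has $2k=2\alpha+2\geq4$ zeros and poles. The same holds for $y$.

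Suppose that $s\in\C(C)$. Apply Proposition \ref{mult} to generators of $\C(x,s)$ and $\C(y,s)$, whose degrees are at least $b/2$. It shows that $\beta=\beta'=0$. Then $s\in\C(x)\cap\C(y)=\C(t)$, which is false.

Suppose that $s\notin\C(C)$. Then $\beta=\beta'=1$. By \eqref{main}, $a=b+O(1)$, and $R_x^\infty$ and $R_y^\infty$ are bounded. By Lemma \ref{common}, the orders of the poles of $f$ and $h$ have a common divisor $d>1$. Hence $s=u^d$, with $u$ in both $\C(x,s)$ and $\C(y,s)$. Let $\bar u$ be the conjugate of $u$ over $\C(C)$. Then $u+\bar u\in\C(x)\cap\C(y)=\C(t)$, and $u\bar u$ is a root of unity. So $u$ has degree at most $2$ over $\C(t)$, whereas its degree is $2d$. Thus Case 3 does not occur. \qed

\section{Indecomposable rational functions}\label{ritt}

\begin{proof}[Proof of Theorem \ref{B}]
Put $x=P$ and $y=Q$. They generate $\C(z)$, so they form a relation. By Theorem \ref{A} we may assume $b<N(0)$. The Galois closure $Z$ of $y$ then has bounded genus. Let $B$ be its Galois group, and let $B_1$ be the subgroup fixing $\C(z)$. It is maximal, because $Q$ is indecomposable.

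Let $x=x_1,\ldots,x_b$ be the conjugates of $x$, and put $L=\C(x_1,\ldots,x_b)$. The group $B$ acts faithfully on $L$, so $[\C(Z):L]=[\C(z):L^{B_1}]$. Since $P$ is indecomposable, $L^{B_1}$ is $\C(x)$ or $\C(z)$.

If $L^{B_1}=\C(x)$, then $L^B=\C(t)$ and $[\C(Z):L]=a$. As $a$ is large and $Z$ has bounded genus, $L$ has genus at most $1$. So $f$ is special.

Assume from now on that $L=\C(Z)$ and that $f$ is not special. For some $i$,
\[
a':=[\C(x_1,x_i):\C(x_1)]\geq a^{1/(b-1)}.
\]
The functions $x_1,x_i$ form a relation of bounded genus in which both have the large degree $a'$. Let $(f_i,h_i)$ be its minimal pair. Since $f(x_1)=f(x_i)$, we have $f=\psi\circ f_i=\psi\circ h_i$ for some $\psi$.

\medskip\noindent\textbf{(Step 1.)} \emph{The relation between $x_1$ and $x_i$ is exceptional.}

The graph of $(x,y)$ has $n\geq a'$. Proposition \ref{uniform} therefore gives a signature $\nu$ for which the defects of $f$ have bounded total index.

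Suppose that $f_i$ is special. Let $c$ be any point such that $\psi(c)$ is not a cusp, and let $o$ be the least common multiple of the indices of $f_i$ over $c$. Since $\deg f_i\geq a'$, Lemma \ref{twelve} provides a point over $c$ which has index $o$ for $f_i$ and is not a defect of $f$. So $\nu(\psi(c))$ is $o$ times the index of $\psi$ at $c$. It is thus divisible by the index of $f$ at every point of $f_i^{-1}(c)$. Hence $\alpha=0$ and $f$ is special, contrary to assumption. The same argument applies to $h_i$, and Theorem \ref{A} gives the claim.

\medskip\noindent\textbf{(Step 2.)} \emph{After a M\"obius change of $x$, all the $F(x_j)$ are proportional.}

By Step 1, $F(\gamma_1x_1)=\lambda F(\gamma_2x_i)$ for M\"obius transformations $\gamma_1,\gamma_2$. Here $\mu\geq a'$, and $f$ lies in both $\C(F\circ\gamma_1)$ and $\C(F\circ\gamma_2)$. If these two fields were different, the indecomposable functions $F\circ\gamma_1$ and $F\circ\gamma_2$ would form a relation of genus $0$. They are not special and have only three branch points, so this would contradict Theorem \ref{A}.

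Hence $F\circ\gamma_1=\gamma\circ F\circ\gamma_2$ with $\gamma$ M\"obius. The three branch points of $F$ have different ramification types, so $\gamma$ is the identity. As $F$ has no deck transformations, $\gamma_1=\gamma_2$, and we may take both to be the identity.

Put $w=F(x_1)$. Every element of $B$ sending $x_1$ to $x_i$ multiplies $w$ by $\lambda^{-1}$. These elements generate $B$, since $B_1$ is maximal. So $F(x_j)=\lambda_jw$ for all $j$, with $\lambda_j\in\C^*$.

\medskip\noindent\textbf{(Step 3.)} \emph{We have $b=2$.}

Consider the splitting field over $\C(w)$ of the polynomials $F(X)-\lambda_jw$. Its group is a subgroup of a product of copies of $S_\mu$, one for each distinct $\lambda_j$, and surjects onto each factor. The monodromy at $w_0/\lambda_j$ is a transposition in one factor only. So the group is the full product.

Suppose that $b\geq3$. The cover corresponding to $\C(x_1,x_2)\subset\C(x_1,x_2,x_3)$ has degree at most $\mu$. The transposition at $w_0/\lambda_3$ fixes at least $(\mu-2)(\mu-3)$ choices of $(x_1,x_2)$. Above each of them it exchanges two choices of $x_3$. Riemann--Hurwitz gives
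\[
2g(Z)-2\geq(\mu-2)(\mu-3)-2\mu,
\]
which is impossible for large $\mu$.

So $b=2$ and $\C(z)=\C(x_1,x_2)$. The deck involution of $Q$ exchanges $x_1$ and $x_2$, and therefore $\lambda^2=1$. This is (III).
\end{proof}

\section{The locus of separated curves in moduli}\label{moduli}

\begin{proof}[Proof of Theorem \ref{C}]
Fix $\varepsilon>0$ and let $g$ be large. The curves of gonality less than $\varepsilon g$ form a closed subset of $M_g$ of dimension at most $(2+2\varepsilon)g$. We show that the other curves in $\Sigma_g$ lie in a closed subset of dimension $O_\varepsilon(1)$.

Let $(C,x,y)$ be a relation of genus $g$ with $a\geq b\geq\varepsilon g$. Then $R_y\leq Kb$ with $K=2+2/\varepsilon$. By Theorem \ref{A}, $b<N(g)$.

If $f$ is special, then $y$ has $O_\varepsilon(1)$ branch points by Lemma \ref{special}. These curves lie in the images of finitely many Hurwitz spaces, each of dimension $O_\varepsilon(1)$.

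Otherwise, Corollary \ref{bounded} bounds $a$ in terms of $g$ and $\varepsilon$, and provides a signature $\nu$. Let $\omega$ be a rational section of $K_{\PP}^{\otimes12}$ with divisor $-\sum_c12(1-1/\nu(c))[c]$. At a point of index $e$ over $c$, the pullback $\omega_1=f^*\omega$ has order $12(e/\nu(c)-1)$. So its polar divisor has degree $O_\varepsilon(1)$. The same holds for $\omega_2=h^*\omega$, and $x^*\omega_1=y^*\omega_2$.

Pairs $(\omega_1,\omega_2)$ with these bounds form a family of finite type and dimension $O_\varepsilon(1)$. Given such a pair, consider the irreducible curves in $\PP\times\PP$ which dominate both factors and on which the two pullbacks agree. By uniqueness of solutions of differential equations, at most $12$ of them pass through a general point. So those of bounded bidegree move in a family of dimension at most $1$. The remaining curves $C$ are therefore normalizations of members of a family of finite type and dimension $O_\varepsilon(1)$. After stratifying this family so that the normalizations vary algebraically, we obtain the claim.

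The hyperelliptic locus gives the matching lower bound. Finally, $\dim M_g=3g-3$, and the $\overline{\mathbb{Q}}$-points of $M_g$ are Zariski dense.
\end{proof}

\end{document}
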